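\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\m}{\mathfrak m}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title[The Hopf conjecture for RCD spaces]{RCD spaces without conjugate points and the Hopf conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an RCD torus without conjugate points is flat. The result
extends to all compact $\RCD(K,N)$ spaces with virtually solvable
fundamental group.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed Riemannian manifold. Then $M$ has no conjugate points
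if and only if any two points of its universal covering are joined by only one
{\it segment}, i.e., by only one shortest curve. If $M$ is a torus, this
condition forces the metric to be flat. In dimension two this is a theorem of
E.~Hopf (\cite{Hopf}). The general case, known as the Hopf conjecture, was
proved by Burago and Ivanov (\cite{BI}).

Both the assumption and the conclusion make sense for length spaces, and one
would like to know for which singular spaces the conjecture is true. Some
infinitesimally Euclidean structure is necessary, since there are non-flat
Finsler tori without conjugate points (\cite{Bus}). On the other hand,
Lebedeva proved the conjecture for polyhedral spaces (\cite{Leb2}).
We settle the problem for $\RCD(K,N)$ spaces, the infinitesimally Hilbertian
metric measure spaces with Ricci curvature at least $K$ and dimension at most
$N$. Throughout the paper, $K\in\R$ and $N<\infty$ are arbitrary. Thus the class
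contains all closed Riemannian manifolds. It also contains their possibly
collapsed limits under a lower Ricci bound, Alexandrov spaces of curvature
bounded below (\cite{Pet}, \cite{ZZ}), and Lipschitz Riemannian metrics whose
Ricci curvature is bounded below as a distribution (\cite{KOV}).

\begin{thm} \label{torus}
Let $(X,d,\m)$ be an $\RCD(K,N)$ space homeomorphic to a torus. If any two
points of the universal covering of $X$ are joined by only one segment, then
$(X,d)$ is isometric to a flat torus.
\end{thm}

It is not necessary to know in advance that $X$ is a manifold. We will say
that a compact $\RCD(K,N)$ space $X$ {\it has no conjugate points} if each
segment in its universal covering $\tilde X$ is contained in a line, i.e., in
an isometric copy of $\R$. For closed Riemannian manifolds this is the usual
notion. Our main result is:

\begin{thm} \label{main}
Let $(X,d,\m)$ be a compact $\RCD(K,N)$ space without conjugate points. If
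$\pi_1(X)$ is virtually solvable, then $(X,d)$ is isometric to a closed flat
Riemannian manifold.
\end{thm}

By Gromov's theorem on groups of polynomial growth, this applies whenever
$\tilde X$ has polynomial volume growth. For smooth manifolds,
Theorem \ref{main} is the combination of \cite{BI} with a result of Croke and
Schroeder (\cite{CS}), from which Kleiner and Lebedeva removed an analyticity
assumption (\cite{Leb1}; see also \cite{IK}).

The next result compares the two ways of expressing the absence of conjugate
points. It reduces Theorem \ref{torus} to Theorem \ref{main}.

\begin{thm} \label{unique}
Let $X$ be a compact $\RCD(K,N)$ space of covering dimension $n\geq1$.
Then the following are equivalent:
\begin{enumerate}
\item $X$ has no conjugate points;
\item Any two points of $\tilde X$ are joined by only one segment, and
$H_n(X;\Z_2)\neq0$.
\end{enumerate}
\end{thm}

\begin{cor} \label{cor}
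Let $X$ be a compact $\RCD(K,N)$ space, such that any two points of $\tilde X$
are joined by only one segment. Then $X$ is a flat manifold in each of the
following cases:
\begin{enumerate}
\item $\pi_1(X)=\Z^k$ with $k>N-1$;
\item $X$ is an Alexandrov space without boundary and $\pi_1(X)$ is virtually
solvable.
\end{enumerate}
\end{cor}

\begin{rem}
The homological condition cannot be omitted. A closed tube around the closed
geodesic of a hyperbolic cylinder is an Alexandrov space with fundamental
group $\Z$, and segments in its universal covering are unique. Note also that
no rigidity can be expected for $\m$, since a flat torus with any smooth
positive density is an $\RCD(K,N)$ space for some $K$ and $N$.
\end{rem}

The argument of Burago and Ivanov is an averaging over the Liouville measure,
and it depends on the invariance of this measure under the geodesic flow. This
is where the difficulty lies. For Alexandrov spaces without boundary the
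invariance is known by the work of Kapovitch, Lytchak and Petrunin (\cite{KLP})
and of Bru\`e, Mondino and Semola (\cite{BMS}), and in case (2) of
Corollary \ref{cor} their theorem could be used instead of our
Section \ref{secflow}. Its proof uses the lower bound on sectional curvature.

Our starting point is a theorem of Honda and Zhang (\cite{HZ}), which shows
that a space as in Theorem \ref{main} is a manifold with a Riemannian metric of
class $W^{1,p}$. The geodesic vector field of such a metric is only
$p$-integrable, so neither the classical theory of flows nor the theory for
Sobolev vector fields applies to it. The Liouville measure can still be
decomposed into solutions of the geodesic equation, but a priori these need not
be locally shortest. The main step of the proof is to show that almost all of
them are (Proposition \ref{liouville}). To do so, we apply elliptic regularity
to the distance function on $\tilde X\times\tilde X$, which controls its mixed
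second derivatives. We then estimate the probability that a solution leaves a
thin neighborhood of the graph of the differential of a squared distance
function.

Section \ref{secprelim} collects the facts on RCD spaces that we need. The
regularity of the distance function is established in Section \ref{secdist},
and the Liouville measure is treated in Section \ref{secflow}. In
Section \ref{secflat} we adapt the argument of \cite{BI} and prove
Theorem \ref{main}. The topological Theorem \ref{unique} and the remaining
statements are proved in Section \ref{secext}.

\section{Preliminaries} \label{secprelim}

All measures $\m$ have full support, and all spaces have more than one point.
By $d_Z$ we denote the distance function from a point or a closed set $Z$.
A {\it geodesic} is a curve of constant speed that is locally a segment.

\subsection{RCD spaces} \label{rcd}
We refer to \cite{Gig} for the calculus on these spaces. We will use the
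following results.

\begin{enumerate}
\item An $\RCD(K,N)$ space is a proper geodesic space of Hausdorff dimension,
and hence of covering dimension, at most $N$ (\cite{Stu}). It has a simply
connected covering, which is again an $\RCD(K,N)$ space (\cite{MW},
\cite{Wang}).

\item An $\RCD(K,N)$ space is {\it non-branching}: if two segments have a
non-trivial initial part in common, then one of them contains the other
(\cite{Deng}).

\item For each $R>1$ there is a constant $C=C(K,N,R)$ with the following
property. If $Z$ is a non-empty closed subset and $\phi\geq0$ is a Lipschitz
function with compact support in $\{1/R<d_Z<R\}$, then
\begin{equation} \label{comparison}
-\int\langle\nabla d_Z,\nabla\phi\rangle\,d\m\leq C\int\phi\,d\m .
\end{equation}
This is the Laplacian comparison theorem of \cite{Gig}, applied to the
$c$-concave function $d_Z^2/2$; see also \cite{CM}.
\end{enumerate}

In addition, we need the following regularity theorem.

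\begin{thm}[Honda and Zhang, \cite{HZ}] \label{hz}
Let $(X,d,\m)$ be a compact $\RCD(K,N)$ space of positive injectivity radius.
Then $X$ is a smooth closed manifold, $d$ is the distance of a Riemannian
metric $g$, and $\m=e^{-f}\vol_g$. In harmonic charts, $g$ and $f$ are of class
$W^{1,p}_{loc}\cap C^{0,\alpha}_{loc}$, for all $p<\infty$ and $\alpha<1$.
\end{thm}

If $n$ is the dimension of the manifold, we will only use the exponent $p=3n$.
The transition maps between harmonic charts are of class $W^{2,p}$. By the
usual smoothing of atlases we may pass to a compatible $C^\infty$ atlas, in
which $g$ and $f$ are still of class $W^{1,3n}$. The scalar product in
\eqref{comparison} is the one defined by $g$, because the minimal weak upper
gradient of a Lipschitz function equals its pointwise Lipschitz constant almost
everywhere (\cite{Che}).

\subsection{Spaces without conjugate points} \label{noconj}

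\begin{lem} \label{basic}
Let $X$ be a compact $\RCD(K,N)$ space without conjugate points. Then any two
points of $\tilde X$ are joined by only one segment, and each geodesic in
$\tilde X$ is a part of a line.
\end{lem}

\begin{proof}
Let $c_1,c_2$ be segments from $x$ to $y$. Extend $c_1$ beyond $x$ to a segment
starting at $x'\neq x$. Its part from $x'$ to $x$, followed by $c_2$, is a
segment as well. Since $\tilde X$ is non-branching, $c_1=c_2$.

Given a geodesic $c$, extend a short piece of it to a line. The maximal
interval containing this piece on which $c$ agrees with the line is closed.
It is also open, again since $\tilde X$ is non-branching.
\end{proof}

In a proper space with unique segments, the segments depend continuously on
their endpoints. Hence $\tilde X$ is contractible. Let $r_0>0$ be such that
each non-trivial deck transformation moves each point by at least $2r_0$.
By Lemma \ref{basic}, each geodesic in $X$ extends to all of $\R$, and each
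geodesic of length less than $r_0$ is the unique segment between its endpoints.
Thus the injectivity radius of $X$ is at least $r_0$, and Theorem \ref{hz}
applies.

In Sections \ref{secdist}, \ref{secflow} and \ref{secflat} we fix such a space
$X$. We write $M$ for the underlying $n$-dimensional manifold, $\tilde M$ for
its universal covering, and $g$ for the Riemannian metric on both.

\subsection{Two facts from analysis} \label{analysis}
Let $F$ be a continuous map of class $W^{1,p}_{loc}$, $p>n$, from an open subset
of $\R^n$ to $\R^n$. Then $F$ is differentiable almost everywhere and, for each
measurable set $A$, the measure of $F(A)$ is at most $\int_A|\det DF|$
(\cite{MM}). In particular, $F$ maps null sets to null sets.

The second fact is a special case of the superposition principle
(\cite{AGS}, Theorem 8.2.1). Let $\mu$ be a probability measure on $\R^l$ and
let $b\in L^2(\mu)$ be a Borel vector field with $\int d\phi(b)\,d\mu=0$ for all
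$\phi\in C_c^\infty(\R^l)$. Then for each $T>0$ there is a probability measure
$\eta$ on $C([0,T],\R^l)$, such that $\eta$-almost every curve $z$ is an
absolutely continuous solution of $\dot z=b(z)$, and such that $z(t)$ has
distribution $\mu$ for every $t$.

\section{The distance function} \label{secdist}

\subsection{Second derivatives}
Since segments can be extended, the Laplacian of a distance function is bounded
from both sides. It is important for us to use this bound in both variables
at the same time.

\begin{prop} \label{regular}
On the complement of the diagonal in $\tilde M\times\tilde M$, the distance $d$
is of class $W^{2,3n}_{loc}$. In particular, it is of class $C^1$ there.
\end{prop}

\begin{proof}
Fix $R>1$ and $y\in\tilde M$, and set $Z=\{d_y\geq R+1\}$. Each segment starting
at $y$ extends to a ray. Therefore $d_Z=R+1-d_y$ on the set
$\Omega=\{1/R<d_y<R\}$. We apply \eqref{comparison} to $d_y$ and to $d_Z$ and get
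$$
\Big|\int\langle\nabla d_y,\nabla\phi\rangle\,d\m\Big|\leq C\int\phi\,d\m
$$
for all Lipschitz functions $\phi\geq0$ with compact support in $\Omega$.
The constant does not depend on $y$. In a chart, this says that the distribution
$\partial_i(a^{ij}\partial_jd_y)$ is a function, locally bounded uniformly in
$y$, where $a^{ij}=e^{-f}\sqrt{\det g}\,g^{ij}$.

The same holds with the two variables interchanged. We add the two equations
and use Fubini's theorem. In each small product chart away from the diagonal,
the Lipschitz function $d$ then satisfies an equation
$$
\partial_i(A^{ij}\partial_jd)=h\in L^\infty ,\qquad 1\leq i,j\leq 2n .
$$
The block diagonal matrix $A$ is continuous, positive definite and of class
$W^{1,3n}$.

Let $D$ be a difference quotient in a coordinate direction and let $A_+$ be the
correspondingly translated matrix. Then
$$
\partial_i(A_+^{ij}\partial_jDd)=Dh-\partial_i\big((DA^{ij})\,\partial_jd\big).
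$$
The right hand side is bounded in $W^{-1,2}$ and $Dd$ is bounded in $L^\infty$,
independently of the step size. The Caccioppoli inequality gives
$d\in W^{2,2}_{loc}$. Hence $d$ is a strong solution of
$$
A^{ij}\partial_i\partial_jd=h-(\partial_iA^{ij})\,\partial_jd\in L^{3n}.
$$
Since $A$ is continuous, $d\in W^{2,3n}_{loc}$ (\cite{GT}, Lemma 9.16).
The last statement is the Sobolev embedding theorem in dimension $2n<3n$.
\end{proof}

\subsection{Directions of lines}
Let $c$ be a line in $\tilde M$ with unit speed and let $y=c(t_0)$. For almost
all $t>t_0$ we have $|\dot c|_g=1$, $|\nabla d_y|_g\leq1$ and
$\langle\nabla d_y,\dot c\rangle=1$. Hence $c$ is of class $C^1$ and
\begin{equation} \label{gradient}
\dot c(t)=\nabla d_y(c(t))\qquad\text{for all } t>t_0 .
\end{equation}
In particular, $|\nabla d_y|_g=1$ away from $y$. For $x\neq y$ we set
$$
L(x,y)=\partial_x\big(\tfrac12d^2(x,y)\big)\in T_x^*\tilde M .
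$$
Then $|L(x,y)|_g=d(x,y)$. By Proposition \ref{regular}, $L$ is continuous and
of class $W^{1,3n}_{loc}$ as a function of both variables.

\begin{lem} \label{onto}
For each $x$, the map
$L(x,\cdot):\tilde M\setminus\{x\}\to T_x^*\tilde M\setminus\{0\}$ is surjective.
\end{lem}

\begin{proof}
Let $v\in T_x\tilde M$ be a unit vector, and set $x_k=x+v/k$ in a chart. Choose
unit speed lines $c_k$ with $c_k(0)=x$ and $c_k(t_k)=x_k$, $t_k>0$. We may
assume that $y_k=c_k(-1)$ converges to a point $y$. By \eqref{gradient} and
Proposition \ref{regular}, the velocities $\dot c_k(t)$, $0\leq t\leq t_k$,
converge uniformly to the unit vector $\nabla d_y(x)$. Their mean values are
positive multiples of $v$. Therefore $\nabla d_y(x)=v$.

The line $c$ with $c(-1)=y$ and $c(0)=x$ has $\dot c(0)=v$. By
\eqref{gradient}, $L(x,c(-r))=r\langle v,\cdot\rangle$ for all $r>0$.
\end{proof}

We do not claim that a line is determined by its initial vector, and we will
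not need it.

\section{The Liouville measure} \label{secflow}

\subsection{Solutions of the geodesic equation}
Consider the Hamiltonian $H(x,\xi)=\frac12|\xi|_g^2$ on $T^*M$. It is of class
$W^{1,3n}_{loc}$. We fix a Borel representative of its Hamiltonian vector field
$$
b=(\partial_\xi H,-\partial_xH).
$$
Choose a smooth function $\chi\geq0$ with support in $[\frac12,2]$, such that
$\mu=\chi(H)\,dx\,d\xi$ is a probability measure on $T^*M$. On the support of
$\mu$ we have $1\leq|\xi|_g\leq2$. The projection of $\mu$ to $M$ is the
normalized Riemannian volume, and the conditional measures on the fibers are
copies of one rotationally symmetric measure on $\R^n$. Note that we use
$\vol_g$ here, and not $\m$.

We have $b\in L^2(\mu)$. Let $\Xi$ be a primitive of $\chi$. For each smooth
function $\phi$ with compact support in a canonical chart, integration by parts
gives
$$
\int d\phi(b)\,d\mu=\int\big(\partial_x\phi\cdot\partial_\xi\Xi(H)
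-\partial_\xi\phi\cdot\partial_x\Xi(H)\big)\,dx\,d\xi=0 .
$$
Fix $T>0$ and embed $T^*M$ properly into a Euclidean space. By Subsection
\ref{analysis}, there is a probability measure $\eta$ on the continuous curves
$z=(x,\xi):[0,T]\to T^*M$ with the following properties:
\begin{enumerate}
\item for each $t$, the distribution of $z(t)$ is $\mu$;
\item almost every curve is absolutely continuous and solves $\dot z=b(z)$.
\end{enumerate}
By (1) and continuity, almost every curve stays in the support of $\mu$.
Moreover, almost every curve spends zero time in a given Lebesgue null set.
Since $\partial_\xi H$ is continuous, $x$ is of class $C^1$ and $\dot x$ is the
vector dual to $\xi$. We discard the null set of curves that leave the support
of $\mu$ or violate this relation.

The aim of this section is the following result.

\begin{prop} \label{liouville}
For $\eta$-almost every curve $z=(x,\xi)$, the projection $x$ is a geodesic
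in $M$.
\end{prop}

For the proof, cover $M$ by finitely many open sets $U$, each relatively compact
in a small coordinate ball $V$ whose chart extends to a neighborhood of
$\bar V$. We identify $V$ with one of its lifts to $\tilde M$ and assume
$\diam V<\frac14$. Choose $\tau_0>0$, such that each curve of speed at most $2$
that starts in $U$ stays in a fixed compact subset of $V$ for the time $\tau_0$.

In the next two subsections we fix one pair $U\subset V$ and set
$$
Y=\{y\in\tilde M:\ \tfrac12\leq d(y,V)\leq3\}.
$$
This is a compact set. We identify $T^*V$ with $V\times\R^n$ and write $|\cdot|$
for the Euclidean norm of the chart. On $V\times Y$, the map $L$ is bounded and
uniformly continuous, and $\partial_xL$, $\partial_yL$ belong to $L^{3n}$.
The constants $C$ and $c$ below are positive and depend only on $M$, $g$, $\chi$
and the cover.

\subsection{The distribution of directions}
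For $(x,\xi)\in T^*V$ define
$$
\theta(x,\xi)=\liminf_{k\to\infty}\ k^n\,
\vol_g\{y\in Y:\ |L(x,y)-\xi|\leq1/k\}.
$$
This is a Borel function with values in $[0,\infty]$. The bound on the mixed
derivative $\partial_yL$ implies that it is rarely small.

\begin{lem} \label{theta}
For all $\kappa>0$ we have $\mu\{(x,\xi)\in T^*V:\theta<\kappa\}\leq C\kappa^2$.
\end{lem}

\begin{proof}
For almost every $x\in V$, the map $L(x,\cdot)$ is of class $W^{1,3n}$ on a
neighborhood of $Y$, with derivative $\partial_yL(x,\cdot)$. Fix such a point
$x$ and a number $\Lambda>0$. Let $Y_x\subset Y$ be the set of points at which
$L(x,\cdot)$ is not differentiable or has a differential of norm greater than
$\Lambda$.

Let $1\leq|\xi|_g\leq2$. By Lemma \ref{onto}, $\xi=L(x,y)$ for some $y$.
Since $d(x,y)=|\xi|_g$, the point $y$ lies in the interior of $Y$.
If $y\notin Y_x$, then for large $k$ the ball of radius $1/(2\Lambda k)$ around
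$y$ is mapped into the ball of radius $1/k$ around $\xi$. In this case
$\theta(x,\xi)\geq c\Lambda^{-n}$.

Thus all $\xi$ with $1\leq|\xi|_g\leq2$ and $\theta(x,\xi)<c\Lambda^{-n}$ lie in
the image of $Y_x$. The density of $\mu$ is bounded. Hence Subsection
\ref{analysis} gives
$$
\mu\{\theta<c\Lambda^{-n}\}
\leq C\iint_{\{|\partial_yL|>\Lambda\}}|\partial_yL|^n
\leq C\Lambda^{-2n}\iint_{V\times Y}|\partial_yL|^{3n}.
$$
It remains to choose $\Lambda$ with $c\Lambda^{-n}=\kappa$.
\end{proof}

\subsection{Deviation from geodesics}
Let $I=[t_0,t_0+\tau]\subset[0,T]$, with $\tau\leq\tau_0$. Denote by $\mathcal Z$
the set of curves $z=(x,\xi)$ with $x(t_0)\in U$. For $z\in\mathcal Z$, $y\in Y$
and $t\in I$ we set
$$
s=1+t-t_0,\qquad w_{z,y}(t)=\xi(t)-\frac1s\,L(x(t),y).
$$
This quantity compares $z$ with the geodesics that leave $y$ at the time
$t_0-1$.

\begin{lem} \label{gronwall}
There is a function $a\in L^2(V\times Y)$, independent of $I$, such that for
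$(\eta\times\vol_g)$-almost all $(z,y)\in\mathcal Z\times Y$ the function
$w=w_{z,y}$ is absolutely continuous and
$$
|\dot w(t)|\leq a(x(t),y)\,|w(t)|\qquad\text{for almost all } t\in I.
$$
\end{lem}

\begin{proof}
Fix $y$ such that $F=L(\cdot,y)$ belongs to $W^{1,2}(V)$. This is true for
almost all $y$. Mollifications $F_k$ converge to $F$ locally uniformly and in
$W^{1,2}_{loc}$. The distribution of $x(t)$ has bounded density. Therefore
$$
\int_{\mathcal Z}\int_I|DF_k-DF|(x(t))\,dt\,d\eta\to0 .
$$
Passing to a subsequence and using that $\dot x$ is bounded, we see that for
almost every $z$ the function $F\circ x$ is absolutely continuous, with
derivative $DF\cdot\dot x$. Hence
\begin{equation} \label{wdot}
\dot w=-\partial_xH(x,\xi)+\frac1{s^2}F-\frac1s\,DF\cdot\partial_\xi H(x,\xi).
\end{equation}

On the other hand, $H(x,F(x))=\frac12d^2(x,y)$, and the differential of the
right hand side is $F$. The matrix $DF$ is symmetric. Thus, almost everywhere
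in $V$,
$$
\partial_xH(x,F)+DF\cdot\partial_\xi H(x,F)=F .
$$
Set $q=F/s$ and divide by $s^2$. Since $H$ is quadratic on the fibers, we get
$$
\frac1{s^2}F=\partial_xH(x,q)+\frac1s\,DF\cdot\partial_\xi H(x,q).
$$
Along almost every curve this holds at almost all times. Now \eqref{wdot}
becomes
$$
\dot w=-\big(\partial_xH(x,\xi)-\partial_xH(x,q)\big)
-\frac1s\,DF\cdot\big(\partial_\xi H(x,\xi)-\partial_\xi H(x,q)\big).
$$
Here $\xi$ and $q$ are bounded, $s\geq1$ and $\xi-q=w$. The claim follows with
$a(x,y)=C\big(|\partial g|(x)+|\partial_xL|(x,y)\big)$.
\end{proof}

Let $\mathcal B\subset\mathcal Z$ be the Borel set of those curves for which
$x|_I$, considered as a curve in $V\subset\tilde M$, is not a segment traversed
with constant speed.

\begin{lem} \label{bad}
We have $\eta(\mathcal B)\leq C\tau^{4/3}$.
\end{lem}

\begin{proof}
For a positive integer $k$ consider the set
$$
\mathcal E_k=\{(z,y)\in\mathcal Z\times Y:\ |w_{z,y}(t_0)|\leq1/k,\ \
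\max_I|w_{z,y}|\geq2/k\}.
$$
Let $(z,y)\in\mathcal E_k$ satisfy the conclusion of Lemma \ref{gronwall}, and
let $t_1$ be the first time at which $|w|=2/k$. Then
$$
\frac1k\leq\int_{t_0}^{t_1}|\dot w|\,dt\leq\frac2k\int_{t_0}^{t_1}a(x(t),y)\,dt .
$$
By the Cauchy--Schwarz inequality,
$$
1\leq4\tau\int_Ia^2(x(t),y)\,\mathbf 1_{\{|w(t)|\leq2/k\}}\,dt .
$$
We integrate this inequality over $\mathcal E_k$. For fixed $t$, the
distribution of $z(t)$ has bounded density on $V\times\R^n$. For fixed $t$, $x$
and $y$, the condition $|w|\leq2/k$ confines $\xi$ to a ball of radius $2/k$.
Since $a$ does not depend on $\xi$, we obtain
\begin{equation} \label{escape}
(\eta\times\vol_g)(\mathcal E_k)\leq C\tau^2k^{-n}\iint_{V\times Y}a^2
\leq C\tau^2k^{-n}.
\end{equation}

Assume that $w_{z,y}$ vanishes on $I$ for some pair $(z,y)$. Then
$\dot x=s^{-1}d_y\nabla d_y$. Hence $\rho=d_y\circ x$ satisfies
$\dot\rho=\rho/s=|\dot x|_g$. It follows that $\rho/s$ is constant and that
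$x|_I$ is a segment of constant speed. Thus $z\notin\mathcal B$.

Since $Y$ is compact, for each $z\in\mathcal B$ we therefore have
$\min_{y\in Y}\max_I|w_{z,y}|>0$. For all large $k$, depending on $z$,
this means that
$$
\{y:\ (z,y)\in\mathcal E_k\}=\{y\in Y:\ |L(x(t_0),y)-\xi(t_0)|\leq1/k\}.
$$
From \eqref{escape} and Fatou's lemma we deduce
$$
\int_{\mathcal B}\theta(z(t_0))\,d\eta\leq C\tau^2 .
$$
The distribution of $z(t_0)$ is $\mu$. Together with Lemma \ref{theta} we get
$$
\eta(\mathcal B)\leq\mu\{\theta<\kappa\}+\frac{C\tau^2}\kappa
\leq C\kappa^2+\frac{C\tau^2}\kappa
$$
for all $\kappa>0$. Now take $\kappa=\tau^{2/3}$.
\end{proof}

\subsection{Almost all solutions are geodesics}

\begin{proof}[Proof of Proposition \ref{liouville}]
Let $l$ be a large integer and $\tau=2T/l$. Consider the $l-1$ overlapping
intervals $[j\tau/2,\,j\tau/2+\tau]$, $0\leq j\leq l-2$. If the restriction of
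$x$ to each of them lifts to a segment of constant speed, then $x$ is a geodesic.
We apply Lemma \ref{bad} to all these intervals and to all sets $U$ of our
cover. Thus the curves whose projection is not a geodesic are contained in a
set of measure at most $Cl\tau^{4/3}$. This tends to $0$ as $l\to\infty$.
\end{proof}

\section{Flatness} \label{secflat}

\subsection{Solvable fundamental groups}
Let $\Gamma=\pi_1(M)$ act on $\tilde M$ by deck transformations, and fix a point
$o\in\tilde M$. The {\it translation length}
$$
\|\gamma\|=\lim_{k\to\infty}\frac1k\,d(o,\gamma^ko)
$$
does not depend on $o$. It is invariant under conjugation, it satisfies
$\|\gamma^k\|=|k|\,\|\gamma\|$, and it is subadditive on commuting elements.

Let $\gamma\neq e$. Since $M$ is compact, the function $x\mapsto d(x,\gamma x)$
attains its minimum, say at $x$. Consider the concatenation of the segments
$[\gamma^kx,\gamma^{k+1}x]$, $k\in\Z$. Each of its pieces of length
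$d(x,\gamma x)$ joins a point to its image under $\gamma$, and is a segment by
minimality. Thus the concatenation is a geodesic, and by Lemma \ref{basic} it is
a line. We deduce
\begin{equation} \label{translation}
\|\gamma\|=\min_x d(x,\gamma x)\geq2r_0 .
\end{equation}
In particular, $\Gamma$ is torsion-free. The following consequence of
\eqref{translation} is known (cf. \cite{CS}, \cite{Con}, \cite{Leb1}). We include
the short proof.

\begin{lem} \label{abelian}
If $\Gamma$ is virtually solvable, then it has a subgroup $A\cong\Z^n$ of finite
index, and $\|\cdot\|$ extends from $A$ to a norm on $A\otimes\R$.
\end{lem}

\begin{proof}
We may assume that $\Gamma$ is solvable. Let $A$ be a maximal abelian normal
subgroup. It acts freely and properly on the contractible $n$-manifold
$\tilde M$, so its rank is at most $n$. The translation length extends to a
seminorm on $A\otimes\R$. By \eqref{translation}, $A$ is discrete in
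$A\otimes\R$, hence a lattice. The convex set $\{\|\cdot\|<2r_0\}$ contains no
non-zero lattice point. By Minkowski's theorem it has finite volume. Therefore
$\|\cdot\|$ is a norm.

Conjugation preserves the lattice and the norm. Hence the centralizer $Z$ of $A$
is a normal subgroup of finite index in $\Gamma$. Assume $Z\neq A$ and let $B/A$
be the last non-trivial term of the derived series of $Z/A$. Then $B$ is normal
in $\Gamma$, and $[B,B]\subset A$ is central in $B$. For $\alpha,\beta\in B$ we
have $[\alpha,\beta]^{k^2}=[\alpha^k,\beta^k]$, and this element moves $o$ by
$O(k)$. Thus $\|[\alpha,\beta]\|=0$, and $B$ is abelian by \eqref{translation}.
This contradicts the choice of $A$.

Hence $A=Z$ has finite index. Its rank is $n$, since $\tilde M/A$ is a closed
aspherical $n$-manifold.
\end{proof}

\subsection{An equivariant map of small energy}
Assume now that $\Gamma=\Z^n\subset\R^n$. The construction in the next lemma,
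based on John's ellipsoid, is due to Burago and Ivanov (\cite{BI}). We pass to a
harmonic map at the end, in order to have a continuous differential.

\begin{lem} \label{map}
There are a Euclidean norm $|\cdot|$ on $\R^n$, a constant $C_0$ and a $C^1$ map
$\Phi:\tilde M\to\R^n$, such that:
\begin{enumerate}
\item $\Phi(\gamma x)=\Phi(x)+\gamma$ for all $\gamma\in\Gamma$;
\item $|\Phi(x)-\Phi(y)|\geq d(x,y)-C_0$ for all $x,y\in\tilde M$;
\item $\int_M|d\Phi|^2\,d\vol_g\leq n\vol_g(M)$, where $|d\Phi|$ is the
Hilbert--Schmidt norm.
\end{enumerate}
\end{lem}

\begin{proof}
Let $|\cdot|$ be the norm whose unit ball is the ellipsoid of maximal volume in
the unit ball of $\|\cdot\|$. By John's theorem (\cite{John}), there are
finitely many unit vectors $e_i$ and numbers $\lambda_i>0$ with
$\sum\lambda_i=n$, such that for all $u\in\R^n$
$$
|\langle e_i,u\rangle|\leq\|u\|\leq|u|
\qquad\text{and}\qquad
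u=\sum\lambda_i\langle e_i,u\rangle e_i .
$$
The second relation says that $u\mapsto(\sqrt{\lambda_i}\langle e_i,u\rangle)_i$
is a linear isometric embedding. Its adjoint has norm $1$, i.e.,
\begin{equation} \label{adjoint}
\Big|\sum\lambda_it_ie_i\Big|^2\leq\sum\lambda_it_i^2
\qquad\text{for all } t_i\in\R .
\end{equation}
Set
$$
h_i(x)=\inf_{\gamma\in\Gamma}\big(\langle e_i,\gamma\rangle+d(\gamma o,x)\big).
$$
Since $|\langle e_i,\gamma\rangle|\leq\|\gamma\|\leq d(o,\gamma o)$, the infimum
is finite. The function $h_i$ is $1$-Lipschitz and satisfies
$h_i(\gamma x)=h_i(x)+\langle e_i,\gamma\rangle$. Hence
$\Phi_0=\sum\lambda_ih_ie_i$ satisfies (1). By \eqref{adjoint}, we have
$|d\Phi_0|^2\leq\sum\lambda_i|dh_i|_g^2\leq n$ almost everywhere.

Let $\Phi$ minimize $\int_M|d\Phi|^2\,d\vol_g$ among the maps $\Phi_0+\psi$ with
$\psi\in W^{1,2}(M,\R^n)$. Then (1) and (3) hold. The components of $\Phi$ solve
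an elliptic equation in divergence form with H\"older continuous coefficients.
Hence they are of class $C^1$ (\cite{GT}, Section 8.11).

Since $\Gamma$ is abelian, the function $x\mapsto d(x,\gamma x)$ is
$\Gamma$-invariant. It is also $2$-Lipschitz. From \eqref{translation} we get
$$
d(o,\gamma o)\leq\|\gamma\|+2\diam M\leq|\gamma|+2\diam M .
$$
This is (2) for points in the orbit of $o$. Since $\Phi$ is Lipschitz and $M$ is
compact, (2) holds for all points, with a larger constant.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{main}]
We have to show that $\tilde M$ is isometric to the Euclidean space. By Lemma
\ref{abelian}, we may pass to a finite covering and assume $\Gamma=\Z^n$.
Let $\Phi$ be as in Lemma \ref{map}. Its differential descends to $M$.

We identify $T^*M$ and $TM$ by means of $g$, and consider $\mu$ as a measure on
$TM$. Its rotational symmetry and Lemma \ref{map}(3) give
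\begin{equation} \label{energy}
\int|d\Phi(v)|^2\,d\mu
=\frac{\int_M|d\Phi|^2\,d\vol_g}{n\vol_g(M)}\int|v|_g^2\,d\mu
\leq\int|v|_g^2\,d\mu .
\end{equation}

Let $T>C_0$ and $\epsilon=C_0/T$. Let $\eta$ be the measure on curves
$[0,T]\to T^*M$ from Section \ref{secflow}. By Proposition \ref{liouville} and
Lemma \ref{basic}, for almost every curve the projection $x$ has constant speed
$\sigma\in[1,2]$, and its lifts to $\tilde M$ are segments. By Lemma
\ref{map}(2), the vector
$$
R=\frac1T\int_0^Td\Phi(\dot x)\,dt
$$
satisfies $|R|\geq\sigma-\epsilon>0$. For each $t$, the distribution of
$\dot x(t)$ is $\mu$. Using \eqref{energy}, we obtain
\begin{align*}
\int\frac1T\int_0^T|d\Phi(\dot x)-R|^2\,dt\,d\eta
&=\int|d\Phi(v)|^2\,d\mu-\int|R|^2\,d\eta\\
&\leq\int\big(\sigma^2-(\sigma-\epsilon)^2\big)\,d\eta\ \leq\ 4\epsilon .
\end{align*}
Moreover, $|\dot x|_g-|d\Phi(\dot x)|\leq\epsilon+|d\Phi(\dot x)-R|$. We take the
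positive part, square it and integrate:
$$
\int\big(|v|_g-|d\Phi(v)|\big)_+^2\,d\mu\leq2\epsilon^2+8\epsilon .
$$
The left hand side does not depend on $T$, so it vanishes. Thus
$|d\Phi(v)|\geq|v|_g$ for $\mu$-almost all $v$, and \eqref{energy} forces
equality almost everywhere. By continuity and homogeneity, $|d\Phi(v)|=|v|_g$ for
all tangent vectors $v$.

Hence $\Phi:\tilde M\to\R^n$ is a local $C^1$ diffeomorphism that preserves the
lengths of curves. Since $\tilde M$ is complete, $\Phi$ is a covering map.
Therefore it is an isometry.
\end{proof}

\section{Extension of segments} \label{secext}

\subsection{Supports of homology classes}
All homology groups have coefficients in $\Z_2$. For a closed subset $A$ of a
space $P$ we write $H_j(P|A)=H_j(P,P\setminus A)$.

Let $P$ be a locally compact, locally contractible, separable metric space of
covering dimension $n$. Then $P$ is an absolute neighborhood retract. Its
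identity factors through $n$-dimensional polyhedra up to arbitrarily small
homotopies. Hence $H_{n+1}(P|A)=0$ for all closed $A$. For closed sets $A_1,A_2$,
the Mayer--Vietoris sequence therefore reads
\begin{equation} \label{mv}
0\to H_n(P|A_1\cup A_2)\to H_n(P|A_1)\oplus H_n(P|A_2)\to H_n(P|A_1\cap A_2).
\end{equation}
Let $A$ be compact, and assume that a class in $H_n(P|A)$ vanishes in $H_n(P|x)$
for all $x\in A$. Then it vanishes on a compact neighborhood in $A$ of each
point. By \eqref{mv} and induction over a finite cover, the class is zero.

We will show that segments can be extended inside the support of a class of top
degree. For the same idea in non-positive curvature see \cite{BKS}.

\begin{proof}[Proof of Theorem \ref{unique}]
If (1) holds, then segments in $\tilde X$ are unique by Lemma \ref{basic}, and
$X$ is a closed manifold by Theorem \ref{hz}. This gives (2).

Assume (2). Contraction along segments shows that $\tilde X$ and all its balls
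are contractible. Thus the remarks above apply to $X$ and to $\tilde X$.
Let $\zeta\in H_n(X)$ be non-zero. A cycle representing $\zeta$ lifts to a locally
finite cycle in $\tilde X$. This cycle defines classes
$\zeta_A\in H_n(\tilde X|A)$, for all compact $A$, compatible with restrictions.
Set
$$
S=\{x\in\tilde X:\ \zeta_x\neq0\}.
$$
Since $\zeta$ cannot vanish at all points of $X$, the set $S$ is not empty.

Let $x\in S$, $y\neq x$ and $r>0$. We claim that there is a point $z\in S$ with
$d(x,z)=r$ and $x\in[y,z]$. Consider the closed set
$$
W=\{z\in\tilde X:\ x\in[y,z]\}.
$$
Its complement contains $y$ and, with each point $z$, the segment $[y,z]$.
Hence the complement is contractible, and $H_n(\tilde X|W)=0$. Set
$W_1=W\cap\{d_x\leq r\}$ and $W_2=W\cap\{d_x\geq r\}$. If the claim fails, the
compact set $W_1\cap W_2$ is disjoint from $S$, so $\zeta_{W_1\cap W_2}=0$.
By \eqref{mv}, the pair $(\zeta_{W_1},0)$ comes from $H_n(\tilde X|W)=0$.
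Since $x\in W_1$, we get $\zeta_x=0$. This contradiction proves the claim.

Since $\tilde X$ is non-branching, the points $z$ obtained for different $r$ lie
on one ray. Thus $[y,x]$ extends beyond $x$ to a ray, and the part of this ray
beyond $x$ lies in $S$.

Choose a point $z\neq x$ on this part, and apply the same statement to $[z,x]$.
We get a ray from $z$ through $x$ that lies in $S$ beyond $x$. The segment $[z,y]$
also passes through $x$, so it is contained in this ray. Hence $y\in S$.
Since $y$ was arbitrary, $S=\tilde X$.

Therefore each segment can be prolonged, as a segment, by any length beyond
either endpoint. Doing this alternately at the two ends, we obtain a line.
\end{proof}

\subsection{Conclusions}
If $X$ is homeomorphic to a torus, then its top homology group does not vanish.
Thus Theorem \ref{torus} follows from Theorem \ref{unique} and Theorem \ref{main}.

In case (1) of Corollary \ref{cor}, the space $X$ is an aspherical absolute
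neighborhood retract, hence homotopy equivalent to the $k$-dimensional torus.
Therefore $H_k(X)\neq0$, and the covering dimension $n$ of $X$ satisfies
$k\leq n\leq N<k+1$. Hence $n=k$ and $H_n(X)\neq0$. In case (2) we have
$H_n(X)\neq0$ as well, since a compact Alexandrov space without boundary has a
fundamental class modulo $2$ (\cite{GP}). In both cases, Theorem \ref{unique} and
Theorem \ref{main} show that $X$ is flat.

\begin{thebibliography}{KOV24}

\bibitem[AGS08]{AGS} L. Ambrosio, N. Gigli and G. Savar\'e,
{\it Gradient flows in metric spaces and in the space of probability measures},
second edition, Birkh\"auser, 2008.

\bibitem[BI94]{BI} D. Burago and S. Ivanov,
Riemannian tori without conjugate points are flat,
{\it Geom. Funct. Anal.} 4 (1994).

\bibitem[BKS16]{BKS} M. Bestvina, B. Kleiner and M. Sageev,
Quasiflats in CAT(0) 2-complexes, {\it Algebr. Geom. Topol.} 16 (2016).

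\bibitem[BMS23]{BMS} E. Bru\`e, A. Mondino and D. Semola,
The metric measure boundary of spaces with Ricci curvature bounded below,
{\it Geom. Funct. Anal.} 33 (2023).

\bibitem[Bus55]{Bus} H. Busemann, {\it The geometry of geodesics},
Academic Press, 1955.

\bibitem[Che99]{Che} J. Cheeger,
Differentiability of Lipschitz functions on metric measure spaces,
{\it Geom. Funct. Anal.} 9 (1999).

\bibitem[CM20]{CM} F. Cavalletti and A. Mondino,
New formulas for the Laplacian of distance functions and applications,
{\it Anal. PDE} 13 (2020).

\bibitem[Con00]{Con} G. Conner,
Discreteness properties of translation numbers in solvable groups,
{\it J. Group Theory} 3 (2000).

\bibitem[CS86]{CS} C. Croke and V. Schroeder,
The fundamental group of compact manifolds without conjugate points,
{\it Comment. Math. Helv.} 61 (1986).

\bibitem[Den25]{Deng} Q. Deng,
H\"older continuity of tangent cones in $\RCD(K,N)$ spaces and applications to
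nonbranching, {\it Geom. Topol.} 29 (2025).

\bibitem[Gig15]{Gig} N. Gigli,
On the differential structure of metric measure spaces and applications,
{\it Mem. Amer. Math. Soc.} 236 (2015).

\bibitem[GP93]{GP} K. Grove and P. Petersen, A radius sphere theorem,
{\it Invent. Math.} 112 (1993).

\bibitem[GT83]{GT} D. Gilbarg and N. Trudinger,
{\it Elliptic partial differential equations of second order}, second edition,
Springer, 1983.

\bibitem[Hop48]{Hopf} E. Hopf, Closed surfaces without conjugate points,
{\it Proc. Nat. Acad. Sci. U.S.A.} 34 (1948).

\bibitem[HZ26]{HZ} S. Honda and R. Zhang,
Regularity and structure of spaces with synthetic Ricci bounds and positive
injectivity radius, arXiv:2608.16021.

\bibitem[IK14]{IK} S. Ivanov and V. Kapovitch,
Manifolds without conjugate points and their fundamental groups,
{\it J. Differential Geom.} 96 (2014).

\bibitem[Joh48]{John} F. John,
Extremum problems with inequalities as subsidiary conditions, in:
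{\it Studies and essays presented to R. Courant}, Interscience, 1948.

\bibitem[KLP21]{KLP} V. Kapovitch, A. Lytchak and A. Petrunin,
Metric-measure boundary and geodesic flow on Alexandrov spaces,
{\it J. Eur. Math. Soc.} 23 (2021).

\bibitem[KOV24]{KOV} M. Kunzinger, A. Ohanyan and A. Vardabasso,
Ricci curvature bounds and rigidity for non-smooth Riemannian and
semi-Riemannian metrics, arXiv:2406.06762.

\bibitem[Leb02]{Leb1} N. Lebedeva,
On the fundamental group of a compact space without conjugate points,
PDMI preprint, 2002.

\bibitem[Leb05]{Leb2} N. Lebedeva,
On spaces of polynomial growth with no conjugate points,
{\it St. Petersburg Math. J.} 16 (2005).

\bibitem[MM73]{MM} M. Marcus and V. Mizel,
Transformations by functions in Sobolev spaces and lower semicontinuity for
parametric variational problems, {\it Bull. Amer. Math. Soc.} 79 (1973).

\bibitem[MW19]{MW} A. Mondino and G. Wei,
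On the universal cover and the fundamental group of an $\RCD^*(K,N)$-space,
{\it J. Reine Angew. Math.} 753 (2019).

\bibitem[Pet11]{Pet} A. Petrunin, Alexandrov meets Lott--Villani--Sturm,
{\it M\"unster J. Math.} 4 (2011).

\bibitem[Stu06]{Stu} K.-T. Sturm, On the geometry of metric measure spaces II,
{\it Acta Math.} 196 (2006).

\bibitem[Wan24]{Wang} J. Wang,
$\RCD^*(K,N)$ spaces are semi-locally simply connected,
{\it J. Reine Angew. Math.} 806 (2024).

\bibitem[ZZ10]{ZZ} H.-C. Zhang and X.-P. Zhu,
Ricci curvature on Alexandrov spaces and rigidity theorems,
{\it Comm. Anal. Geom.} 18 (2010).

\end{thebibliography}

\end{document}
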